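\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\advance\hoffset-15mm \advance\textwidth30mm

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{exa}[thm]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\cF}{\mathcal F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Tits alternative for connected transformation groups]{Tits alternative for connected groups of diffeomorphisms and of holomorphic automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

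\begin{abstract}
By results of Brin--Squier and Ghys--Sergiescu, the Tits alternative fails for groups of diffeomorphisms. We establish it, in every dimension, for two classes of connected groups. A closed arcwise connected group of diffeomorphisms of an $n$-manifold either contains a nonabelian free subgroup or is solvable of derived length at most $2n$. In particular, any arcwise connected group of diffeomorphisms that satisfies a law is solvable. A group of automorphisms of a complex manifold generated by flows, closed or not, is solvable or contains a nonabelian free subgroup. As a tool, we show that the orbits of any arcwise connected group of diffeomorphisms are smooth immersed submanifolds.
\end{abstract}
\maketitle

{\footnotesize\tableofcontents}

\section*{Introduction}

Our manifolds are smooth, Hausdorff, second countable and without boundary. The group $\Diff(M)$ of a manifold $M$ carries the topology of uniform convergence of all derivatives on compact sets, which makes it a Polish group. A subgroup $G$ is \emph{arcwise connected} if each of its elements is joined to the identity by a continuous path in $G$. It is \emph{smoothly connected} if these paths can be chosen smooth as maps $[0,1]\times M\to M$. For instance, any group generated by flows of complete vector fields is smoothly connected. By a \emph{free subgroup} we always mean a nonabelian one.

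A complex linear group without free subgroups is virtually solvable \cite{Tit72}. For an arcwise connected subgroup $G$ of a Lie group one can say more. By Yamabe's theorem \cite{Yam50} $G$ is a connected Lie subgroup, and so it is solvable or contains a free subgroup.

Alternatives of this kind are known for several infinite-dimensional groups of algebraic origin. They hold for birational transformations of surfaces \cite{Can11,Ure21} and for groups generated by finitely many root subgroups on toric varieties \cite{AZ22}. Much less is known in the transcendental setting. The alternative fails in $\Diff(S^1)$ \cite{BS85,GS87}. It is open for germs of biholomorphisms \cite[Problem~6.1]{CD22} and, as far as we know, for holomorphic automorphisms of $\CC^n$, $n\ge2$. Navas \cite{Nav14} considers the weaker question whether a group acting faithfully on a manifold and satisfying a law must be virtually solvable. Free subgroups have been constructed in particular large groups, see \cite{Gra88,AW15}. On the other side, Epstein and Thurston \cite{ET79} bound by $2n$ the derived length of a Lie algebra of vector fields on an $n$-manifold that is already known to be solvable.

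We consider these problems for connected groups, with no restriction on the manifold. Our first result (Theorem~\ref{thm:closed}) reads as follows.

\begin{thm}\label{thm:A}
Let $M$ be a manifold of dimension $n$ and let $G\subset\Diff(M)$ be an arcwise connected subgroup. Then either $G$ is solvable of derived length at most $2n$, or the closure of $G$ contains a free subgroup.
\end{thm}

The bound is sharp, see Example~\ref{exa:sharp}. A law passes to the closure, so the question on laws has a positive answer for all arcwise connected groups.

\begin{cor}
An arcwise connected subgroup of $\Diff(M)$ that satisfies a nontrivial law is solvable.
\end{cor}

For the group $\Aut(X)$ of holomorphic automorphisms of a complex manifold $X$ we find the free subgroup without passing to the closure (Theorem~\ref{thm:hol}).

\begin{thm}\label{thm:B}
A smoothly connected subgroup of $\Aut(X)$ is solvable or contains a free subgroup. If a family of $\RR$-complete holomorphic vector fields on $X$ generates a nonsolvable Lie algebra, then the group generated by their flows contains a free subgroup.
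\end{thm}

A continuous path of diffeomorphisms has no velocity, so Theorem~\ref{thm:A} offers no vector fields to start with. We replace them by Theorem~\ref{thm:orbit}, which says that \emph{every orbit of an arcwise connected subgroup of $\Diff(M)$ is a smooth immersed submanifold}. For groups generated by flows this is due to Stefan and Sussmann \cite{Ste74,Sus73}, and for groups of left translations of a Lie group it is Yamabe's theorem.

In Section~\ref{sec:trans} we apply the orbit theorem to frame bundles and attach to a transitive action a primitive Lie algebra of formal vector fields. In the absence of free subgroups, Cartan's classification leaves two nonsolvable possibilities, namely all vector fields in one real or one complex variable. We exclude them for closed groups in Section~\ref{sec:closed}, and for general orbits on complex manifolds in Section~\ref{sec:hol}.

We do not know whether the closure can be omitted in Theorem~\ref{thm:A}. By Corollary~\ref{cor:line}, for smoothly connected groups this is equivalent to the following special case, which we leave open.

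\begin{conj}\label{conj}
A smoothly connected subgroup of $\Diff(\RR)$ without free subgroups is solvable.
\end{conj}

\section{Preliminaries}

\subsection{Free subgroups and laws}
The property of having no free subgroup is inherited by subgroups, quotients and central extensions. We use the following consequence of \cite{Tit72}.

\begin{thm}\label{thm:Tits}
A connected Lie group without free subgroups is solvable.
\end{thm}

For $\KK=\RR$ or $\CC$, let $J_k(\KK)$ be the identity component of the group of $k$-jets of invertible series in $u\KK[[u]]$ under composition. Thus $J_k(\RR)\subset J_k(\CC)$. The next fact is well known.

\begin{lem}\label{lem:nolaw}
No nontrivial word $w$ in two letters is a law in all the groups $J_k(\RR)$.
\end{lem}

\begin{proof}
Lift a free subgroup of $\mathrm{PSL}_2(\RR)$ to the line and identify the line with $(0,1)$. This gives increasing homeomorphisms $a,b$ of $[0,1]$ with $w(a,b)\ne\id$. The inequality persists for their Bernstein polynomials of large degree, which fix the endpoints and have positive derivative on $[0,1]$. For these polynomials $w(a,b)$ is analytic, so its Taylor series at $0$ is not the identity.
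\end{proof}

\subsection{Dimension and homogeneity}
We use \v{C}ech cohomology with integer coefficients. Recall that $H^j(C,A)=H^j_c(C\setminus A)$ for a compact pair $(C,A)$.

\begin{thm}[Alexandroff; see {\cite[Chapter~VIII]{HW41}}]\label{thm:Alex}
Let $C$ be a compact metrizable space of finite covering dimension $d$. Then $H^d_c(U)\neq0$ for some open $U\subset C$, and $H^{d+1}_c(V)=0$ for all locally closed $V\subset C$.
\end{thm}

The next theorem was proved in \cite{RSS96} in class $C^1$. For the higher regularity see \cite[Theorem~B]{Wil13}.

\begin{thm}[Repov\v{s}--Skopenkov--\v{S}\v{c}epin, Wilkinson]\label{thm:RSS}
Let $S$ be a locally compact subset of a manifold $M$. Assume that for all $y,y'\in S$ some germ of diffeomorphism $(M,y)\to(M,y')$ sends the germ $(S,y)$ onto $(S,y')$. Then $S$ is a smooth submanifold.
\end{thm}

\subsection{Formal vector fields}
Let $W_q$ be the Lie algebra of formal vector fields at $0\in\RR^q$, with the jet topology. For a subalgebra $L$, let $L_0$ consist of its fields vanishing at $0$. One calls $L$ \emph{transitive} if $\dim L/L_0=q$. In this case $L_0$ contains no nonzero ideal of $L$. If moreover $L_0$ is a maximal subalgebra, $L$ is \emph{primitive}.

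Put $\fw(\KK)=\KK[[u]]\,\partial/\partial u$. These are nonabelian simple Lie algebras. We have $\fw(\RR)=W_1$, and we regard $\fw(\CC)$ as a real subalgebra of $W_2$.

\begin{thm}[Cartan's classification; see \cite{MT70,Shn70} for the real case]\label{thm:Cartan}
Let $L\subset W_q$ be a closed primitive subalgebra of infinite dimension. If the linear parts of the fields in $L_0$ form a solvable Lie algebra, then a formal change of coordinates takes $L$ to $\fw(\RR)$ or to $\fw(\CC)$.
\end{thm}

Indeed, the full list consists of the algebras of all fields, of contact fields, and of fields preserving a volume form or a symplectic form up to prescribed constant factors, in real or complex variables. In two or more variables the linear parts contain a copy of $\mathfrak{sl}_2(\RR)$.

\subsection{Transverse frames}\label{ss:frames}
Let $\cF$ be a foliation of codimension $q$ on a manifold $N$. We allow the foliation by points.

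\begin{thm}[Epstein--Millett--Tischler \cite{EMT77}]\label{thm:EMT}
Some leaf of $\cF$ has trivial holonomy.
\end{thm}

A \emph{transverse $k$-frame} at $x\in N$ is the $k$-jet of a germ of diffeomorphism $\varphi$ from $(\RR^q,0)$ to the local leaf space at $x$. These frames form a principal bundle $\Fr^k\to N$. Its structure group is the group $J_k^q$ of $k$-jets of diffeomorphisms of $(\RR^q,0)$.

The \emph{canonical form} $\theta^k$ on $\Fr^{k+1}$ takes values in the space of $k$-jets of vector fields at $0\in\RR^q$. On the tangent vector of a curve of frames $\varphi_t$ its value is the $k$-jet of $\frac{d}{dt}\big|_{t=0}\,\varphi_0^{-1}\circ\varphi_t$. We keep the same notation for pullbacks to higher frame bundles. The following properties are standard, see \cite{BR73}.
\begin{itemize}
\item The form $\theta^k$ is the truncation of $\theta^{k+1}$, and it is invariant under all diffeomorphisms preserving $\cF$.
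\item The kernel of $\theta^0$ consists of the vectors whose projection to $N$ is tangent to $\cF$.
\item On $\Fr^{k+2}$ one has
\begin{equation}\label{eq:MC}
d\theta^k(v,v')=[\theta^{k+1}(v),\theta^{k+1}(v')],
\end{equation}
where the bracket of two $(k+1)$-jets is a $k$-jet.
\end{itemize}

\subsection{Path groups}
The continuous paths $\gamma\colon[0,1]\to\Diff(M)$ with $\gamma(0)=\id$ form a Polish group under pointwise multiplication, in the compact-open topology. For $s\in[0,1]$ the formula $\gamma_s(t)=\gamma(st)$ defines a continuous endomorphism $\gamma\mapsto\gamma_s$.

\begin{defi}
A \emph{path group} is a subgroup $H$ stable under all these endomorphisms. An \emph{action} of $H$ on a manifold $N$ is a continuous homomorphism $H\to\Diff(N)$. We say that $H$ \emph{acts without free subgroups} if its image in $\Diff(N)$ has none.
\end{defi}

The homotopy $(s,\gamma)\mapsto\gamma_s$ shows that a path group is contractible and locally arcwise connected. The derived subgroup $H'$ and the closure of a path group $H$ are path groups. A path group acts on $M$ via $\gamma\mapsto\gamma(1)$. Every arcwise connected subgroup $G\subset\Diff(M)$ is the image of a path group, namely the group of all paths in $G$.

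\section{Orbits of arcwise connected groups}

This section is devoted to the following theorem.

\begin{thm}\label{thm:orbit}
Let a path group $H$ act on a manifold $N$. Then every orbit $O$ is a connected, injectively immersed, smooth submanifold, and the homomorphism $H\to\Diff(O)$ is continuous. A smooth equivariant map between two manifolds with $H$-actions restricts to a submersion of each orbit onto its image.
\end{thm}

Dimension theory was applied to arcwise connected transformation groups by Gleason and Palais \cite{GP57}. Theorem~\ref{thm:RSS} has been used to prove regularity in partially hyperbolic dynamics \cite{Wil13,RHV20}. The difficulty here is that an orbit need not be locally compact. We overcome it with the next lemma. By a \emph{trajectory} we mean a curve $t\mapsto\gamma(t)y$, where $\gamma$ is a continuous path in $H$ starting at $1$.

\begin{lem}\label{lem:S}
For every $x\in N$ there are a compact set $A\subset N$ and a nonempty closed subset $S$ of $N\setminus A$, contained in $Hx$, with the following properties.
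\begin{enumerate}
\item[(a)] Every point of $S$ has a neighborhood $B$ in $N$ such that $gS\cap B=S\cap B$ for all $g\in H$ close to $1$.
\item[(b)] A trajectory that starts in $S$ and avoids $A$ stays in $S$.
\item[(c)] If $V$ is a neighborhood in $N$ of a point $y\in S$, then all points of $S$ close to $y$ are joined to $y$ by trajectories contained in $V$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the compact sets $\Phi(Q)x$, where $\Phi\colon Q\to H$ is a continuous map from a cube of any finite dimension. Choose one of them, $C=\Phi(Q)x$, of the largest possible covering dimension $d\le\dim N$. By Theorem~\ref{thm:Alex} there is an open set $U=C\setminus A$ in $C$ with $H^d_c(U)\ne0$. Put
\[
S=\{y\in U\mid H^d_c(V)\to H^d_c(U)\text{ is nonzero for every open }V\subset U\text{ containing }y\}.
\]
This set is closed in $U$, hence in $N\setminus A$. Since $H_c^{d+1}$ vanishes, the Mayer--Vietoris sequence shows that $H^d_c(U)$ is generated by the images of the $H^d_c(V_i)$ for any open cover $(V_i)$ of $U$. Hence $S\neq\emptyset$.

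Let $\gamma$ be a path in $H$ starting at $1$, and let $B\subset N$ be an open set disjoint from all the sets $\gamma(t)A$. We claim that
\begin{equation}\label{eq:const}
\gamma(t)S\cap B\quad\text{does not depend on }t.
\end{equation}
The compact set $Z=\gamma([0,1])C$ has dimension at most $d$, by the maximality of $d$. For an open set $V\subset B$ the maps of pairs $\gamma(t)\colon(C,A)\to(Z,Z\setminus V)$ are homotopic. So they all induce the same homomorphism $h_V\colon H^d_c(Z\cap V)\to H^d_c(U)$. For each $t$ it factors as
\[
H^d_c(Z\cap V)\longrightarrow H^d_c(\gamma(t)C\cap V)\cong H^d_c(C\cap\gamma(t)^{-1}V)\longrightarrow H^d_c(U).
\]
The first arrow is the restriction to a closed subset. It is surjective because $H_c^{d+1}$ of the complement vanishes. The last arrow is the map in the definition of $S$. Therefore a point $y\in B$ lies in $\gamma(t)S$ if and only if $h_V\ne0$ for all open $V\subset B$ containing $y$. This condition does not involve $t$, which proves \eqref{eq:const}.

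Since $H$ is locally arcwise connected and $A$ is compact, \eqref{eq:const} gives (a). For a trajectory avoiding $A$, the set of times when it lies in $S$ is closed, and it is open by (a). This gives (b).

For (c), let $f\colon Q\to C$ be the map $r\mapsto\Phi(r)x$. Cover the fiber $f^{-1}(y)$ by open balls in $Q$ centered on this fiber and mapped by $f$ into $V$. By compactness, any $y'\in C$ close to $y$ equals $f(r_1)$ for a point $r_1$ in one of these balls. If $r_t$ is the segment from its center $r_0$ to $r_1$, then $t\mapsto\Phi(r_t)\Phi(r_0)^{-1}y$ is the required trajectory.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
Take $S\subset O$ as in Lemma~\ref{lem:S}. Its translates $gS$ have the same properties, with $gA$ in place of $A$. By (b) and (c), two translates through a common point have the same germ there. In particular, if $y,y'\in S$ and $gy=y'$, then $g$ sends $(S,y)$ onto $(S,y')$. By Theorem~\ref{thm:RSS}, $S$ is a smooth submanifold.

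The translates $gS$ cover $O$ and make it an injectively immersed submanifold on which $H$ acts by diffeomorphisms. Trajectories are continuous in $O$ by (b), so $O$ is connected. It is second countable since it also carries a Riemannian metric. By (a), the elements close to $1$ map a small compact piece of a given translate into that translate. Hence $H\to\Diff(O)$ is continuous.

Let a smooth equivariant map send $O$ onto an orbit $O_1$. By (c) for $O$ and (b) for $O_1$, it locally takes values in one of the submanifolds covering $O_1$. So $O\to O_1$ is smooth. It has constant rank and is surjective, hence it is a submersion by Sard's theorem.
\end{proof}

\begin{cor}\label{cor:cover}
A transitive action of a path group $H$ on $O$ lifts to a transitive action on the universal cover $\tilde O$. If the former is without free subgroups, so is the latter.
\end{cor}

\begin{proof}
The action lifts because $H$ is contractible and locally arcwise connected. Each orbit in $\tilde O$ submerses onto $O$, so it is open, and thus there is only one. The lifted action commutes with the deck transformations. Hence the image of $H$ in $\Diff(\tilde O)$ is a central extension of its image in $\Diff(O)$.
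\end{proof}

\section{The case of a transitive action}\label{sec:trans}

Throughout this section a path group $H$ acts transitively and without free subgroups on a simply connected manifold $N$ of positive dimension. We fix an $H$-invariant foliation $\cF$ of the least possible positive codimension $q$. By Theorem~\ref{thm:EMT} and transitivity, all its leaves have trivial holonomy.

Let $F$ be the leaf through a point $x$ and let $K\subset H$ be the stabilizer of $F$. Fix a compatible sequence $p=(p_k)$ of transverse frames at $x$. Holonomy identifies the local leaf spaces at all points of $F$, so $K$ acts on the local leaf space at $x$. Writing this action in the frames $p_k$ we get homomorphisms $\rho_k\colon K\to J_k^q$.

\begin{prop}\label{prop:trans}
For a suitable choice of $p$ one of the following holds:
\begin{enumerate}
\item[(1)] every arcwise connected subgroup of the closure of $H''$ in $H$ preserves each leaf of $\cF$;
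\item[(2)] $q=1$ and $\rho_k(K)=J_k(\RR)$ for all $k$;
\item[(3)] $q=2$ and $\rho_k(K)=J_k(\CC)$ for all $k$.
\end{enumerate}
\end{prop}

We need three lemmas. By Theorem~\ref{thm:orbit} the orbits $P_k=Hp_k\subset\Fr^k$ are connected manifolds, and the projections $P_{k+1}\to P_k\to N$ are surjective submersions.

\begin{lem}\label{lem:fibers}
The fibers of $P_k\to N$ are connected.
\end{lem}

\begin{proof}
The group $R=\{a\in J_k^q\mid P_ka=P_k\}$ acts on $P_k$ by diffeomorphisms, simply transitively on each fiber. It commutes with the transitive group $H$. So an element of $R$ preserving one component of one fiber preserves all components of all fibers. Such elements form a normal subgroup $R^\circ$, whose orbits are these components.

Let $\sigma$ be a section of $P_k\to N$ over a ball $B$. The union of the fiber components that meet a given section of a submersion is open. Hence the preimage of $B$ is the disjoint union of the open sets $\sigma(B)aR^\circ$, $a\in R/R^\circ$. Thus $P_k/R^\circ\to N$ is a connected covering. Since $N$ is simply connected, $R=R^\circ$.
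\end{proof}

By invariance, the space $L^k=\theta^k(T_uP_{k+1})$ does not depend on $u\in P_{k+1}$. Truncation maps $L^{k+1}$ onto $L^k$. Set
\[
L=\varprojlim L^k\subset W_q .
\]
Changing $p$ transforms $L$ by the corresponding formal change of coordinates.

\begin{lem}\label{lem:prim}
$L$ is a closed primitive subalgebra of $W_q$.
\end{lem}

\begin{proof}
On $P_{k+2}$ the form $\theta^k$ takes values in $L^k$, hence so does $d\theta^k$. By \eqref{eq:MC} we get $[L^{k+1},L^{k+1}]\subset L^k$. So $L$ is a closed subalgebra. It is transitive since $P_1\to N$ is a submersion.

Let $E$ be a subalgebra with $L_0\subset E\subset L$, and let $\Pi\subset\RR^q$ be its space of values at $0$. The condition $\theta^0\in\Pi$ defines an $H$-invariant distribution on $P_1$ of codimension $q-\dim\Pi$. On its pullback to $P_2$ the values of $\theta^1$ are $1$-jets of elements of $E$. So by \eqref{eq:MC} the values of $d\theta^0$ there lie in $\Pi$, and the distribution is integrable. It contains the tangent spaces of the fibers of $P_1\to N$. By Lemma~\ref{lem:fibers} it descends to an invariant foliation on $N$ of the same codimension. The minimality of $q$ gives $\Pi=0$ or $\Pi=\RR^q$, that is, $E=L_0$ or $E=L$.
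\end{proof}

\begin{lem}\label{lem:isotropy}
The group $\rho_k(K)$ is the connected Lie subgroup of $J_k^q$ whose Lie algebra is the space $L_0^k$ of $k$-jets of elements of $L_0$.
\end{lem}

\begin{proof}
The preimage $P_F$ of $F$ in $P_{k+1}$ equals $Kp_{k+1}$. It is a connected manifold by Lemma~\ref{lem:fibers}. Transporting frames to $x$ by holonomy and comparing them with $p_k$, we get a smooth map $\tau\colon P_F\to J_k^q$ with $\tau(gp_{k+1})=\rho_k(g)$. By the definition of $\theta^k$, its restriction to $P_F$ is the pullback under $\tau$ of the left Maurer--Cartan form.

The tangent spaces of $P_F$ are cut out in those of $P_{k+1}$ by $\theta^0=0$. So $\theta^k$ maps each of them onto $L_0^k$. It follows that $\tau(P_F)$ lies in the indicated connected subgroup and contains a neighborhood of $1$ there. Since $\tau(P_F)=\rho_k(K)$ is a group, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trans}]
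The homomorphism $\rho_1$ factors through the image of $K$ in $\Diff(N)$. So the connected Lie group $\rho_1(K)$ has no free subgroup and is solvable. If $\dim L=\infty$, then by Theorem~\ref{thm:Cartan} we can choose $p$ so that $L=\fw(\RR)$ or $L=\fw(\CC)$. Lemma~\ref{lem:isotropy} then gives (2) or (3), respectively.

Suppose that $\dim L<\infty$. For large $k$ we have $L\cong L^{k+1}\cong L^k$. By \eqref{eq:MC}, $\omega=-\theta^k$ is an $L$-valued form on $P=P_{k+2}$ satisfying the Maurer--Cartan equation. Let $\Lambda$ be the simply connected Lie group with Lie algebra $L$. On the universal cover $\tilde P$ there is a map $\delta\colon\tilde P\to\Lambda$, unique up to left translation, that pulls the Maurer--Cartan form back to $\omega$. It is a submersion. Since $\omega$ is invariant, we get a continuous homomorphism $\chi\colon H\to\Lambda$ with
\[
\delta(gu)=\chi(g)\delta(u),\qquad g\in H,\ u\in\tilde P.
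\]
By Corollary~\ref{cor:cover} the action on $\tilde P$ is transitive and without free subgroups. Hence $\chi(H)$ is open, so it equals $\Lambda$, and $\Lambda$ has no free subgroup. By Theorem~\ref{thm:Tits}, $L$ is solvable.

Let $\fa$ be a minimal nonzero ideal of $L$. It is abelian, and $L=L_0+\fa$ by primitivity. The centralizer of $\fa$ in $L_0$ is an ideal of $L$, hence it is zero. Thus the solvable algebra $L_0$ acts on $\fa$ faithfully and irreducibly, and by Lie's theorem it is abelian. Therefore $L''=0$ and $\Lambda''=1$, so the closure of $H''$ lies in $\ker\chi$.

Each orbit in $\tilde P$ of an arcwise connected subgroup of $\ker\chi$ lies in a connected component of a fiber of $\delta$. The form $\theta^0$ vanishes on this component, so the component projects into a leaf of $\cF$. This proves (1).
\end{proof}

In what follows, cases (2) and (3) always refer to the situations $L=\fw(\RR)$ and $L=\fw(\CC)$ obtained in this proof.

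\section{The case of a closed group}\label{sec:closed}

We can now prove Theorem~\ref{thm:A}.

\begin{thm}\label{thm:closed}
Let $\dim M=n$ and let $G\subset\Diff(M)$ be an arcwise connected subgroup whose closure $\bar G$ has no free subgroup. Then $G^{(2n)}=1$.
\end{thm}

The following lemma rests on a category argument of the kind used for Lie groups in \cite{Eps71}.

\begin{lem}\label{lem:Baire}
If the path group $H$ is Polish, then cases {\rm(2)} and {\rm(3)} of Proposition~\ref{prop:trans} do not occur.
\end{lem}

\begin{proof}
Give the leaf $F$ its manifold topology. The map $g\mapsto(g,gx)$ identifies $K$ with a closed subset of $H\times F$. This makes $K$ a Polish space on which left translations are homeomorphisms.

For a nontrivial word $w$, let $C_w\subset K\times K$ be the closed set of pairs $(a,b)$ such that $w(a,b)$ acts trivially on $N$. Since $H$ acts without free subgroups, these countably many sets cover $K\times K$. By Baire's theorem some $C_w$ contains a product $U\times V$ of nonempty open sets.

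Suppose that $\rho_k(K)=J_k(\KK)$ for all $k$. Countably many translates of $U$ cover $K$, so $\rho_k(U)$ is not a null set in $J_k(\KK)$. The same holds for $\rho_k(V)$. A proper analytic subset of the connected Lie group $J_k(\KK)$ is a null set. Applying this to each variable in turn, we see that $w$ is a law in $J_k(\KK)$ for every $k$. This contradicts Lemma~\ref{lem:nolaw}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $H_0$ be the group of all paths in $\bar G$ starting at the identity, and let $H_{j+1}$ be the closure of $H_j''$. These are Polish path groups acting on $M$ without free subgroups. The image of $H_j$ in $\Diff(M)$ contains $G^{(2j)}$.

Let $x\in M$ and suppose that the orbit $O=H_jx$ has positive dimension. By Corollary~\ref{cor:cover}, Proposition~\ref{prop:trans} applies to the action of $H_j$ on $\tilde O$. By Lemma~\ref{lem:Baire} we are in case (1). So $H_{j+1}x$ is contained in the image of a leaf of positive codimension in $\tilde O$, and
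\[
\dim H_{j+1}x<\dim H_jx.
\]
Hence the connected manifold $H_nx$ is a point. As $x$ is arbitrary, $G^{(2n)}=1$.
\end{proof}

\section{The case of a complex manifold}\label{sec:hol}

Here we prove Theorem~\ref{thm:B}. For a smoothly connected group $G\subset\Diff(M)$, let $\fg(G)$ be the $C^\infty$-closure of the vector space of initial velocities of smooth paths in $G$ starting at the identity. It is $G$-invariant, and it contains the velocity field of such a path at any time. Differentiating the action of $G$ shows that $\fg(G)$ is a Lie algebra.

The group $G'$ is again smoothly connected. If a path $\gamma$ has initial velocity $\eta$, then $g\gamma(t)g^{-1}\gamma(t)^{-1}$ has initial velocity $g_*\eta-\eta$. Differentiating in $g$ gives
\begin{equation}\label{eq:derived}
[\fg(G),\fg(G)]\subset\fg(G').
\end{equation}

\begin{thm}\label{thm:hol}
Let $X$ be a complex manifold and let $G\subset\Aut(X)$ be a smoothly connected subgroup without free subgroups. Then $G$ and $\fg(G)$ are solvable.
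\end{thm}

\subsection{Smoothly connected groups}\label{ss:smooth}
In this subsection $G\subset\Diff(M)$ is any smoothly connected group without free subgroups, $\fg=\fg(G)$, and $H$ is the path group of all smooth paths in $G$. Let $O=Gx$ be an orbit of positive dimension. We apply Section~\ref{sec:trans} to $N=\tilde O$, with a base point over $x$.

Smooth paths in $G$ restrict to smooth isotopies of $O$ and lift to $N$. Hence each $\xi\in\fg$ induces a vector field on $N$ preserving $\cF$. Its normal component $\bar\xi$ is invariant under holonomy and gives a vector field on each local leaf space. Taking the Taylor series of $\bar\xi$ in the frame $p$ we get a homomorphism $T\colon\fg\to W_q$. The $k$-jet of $T(\xi)$ depends only on the $k$-jet of $\xi$ at $x$.

\begin{lem}\label{lem:dense}
The closure of $T(\fg)$ is $L$.
\end{lem}

\begin{proof}
The prolongations of the fields of $\fg$ are tangent to $P_{k+1}$. Their values form a distribution which is $H$-invariant, hence of constant rank, and involutive. Every point of $P_{k+1}$ is reached from $p_{k+1}$ by a smooth curve $s\mapsto\gamma_sp_{k+1}$, $\gamma\in H$, tangent to this distribution. So the distribution is the whole tangent bundle. It remains to note that $\theta^k$ sends the value of the prolongation of $\xi$ at $p_{k+1}$ to the $k$-jet of $T(\xi)$.
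\end{proof}

\begin{lem}\label{lem:leafspace}
In case {\rm(2)} of Proposition~\ref{prop:trans} the leaf space $Y=N/\cF$ is diffeomorphic to $\RR$. Case {\rm(3)} does not occur.
\end{lem}

\begin{proof}
Assume that $L=\fw(\KK)$. If $\KK=\CC$, then $\rho_1(K)=\CC^*$, so the frames in $P_1$ define a complex structure on the normal bundle of $\cF$, invariant under $H$ and under holonomy. Thus in both cases the normal bundle is a line bundle over $\KK$.

By Lemma~\ref{lem:dense} there are $\xi_0,\xi_1\in\fg$ such that $T(\xi_0)$ and $T(\xi_1)$ have the $1$-jets of $\partial/\partial u$ and $u\,\partial/\partial u$. The function $\bar\xi_1/\bar\xi_0$ is defined on the open union of leaves $\{\bar\xi_0\ne0\}$ and is constant on each leaf. It is a coordinate on the local leaf space at the base point. So each leaf meets a small foliation chart in at most one plaque. By transitivity, $Y$ is covered by countably many open sets $U_i$ diffeomorphic to balls.

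Such a homogeneous space is Hausdorff, by the following argument from \cite{BG08}. By Baire's theorem some point $y$ lies on the boundary of no $U_i$. For each $i$ it lies either in $U_i$ or outside its closure, so it is separated from every other point. By transitivity all points have this property.

If $\KK=\RR$, then $Y$ is a simply connected $1$-manifold, because $N$ is simply connected and the submersion $N\to Y$ has connected fibers. If $\KK=\CC$, then $Y$ is a connected Riemann surface on which $H$ acts by automorphisms. By uniformization, an automorphism of $Y$ is determined by its $2$-jet at a point. This contradicts $\rho_3(K)=J_3(\CC)$.
\end{proof}

\begin{cor}\label{cor:line}
If Conjecture~\ref{conj} holds, then on any manifold every smoothly connected group of diffeomorphisms without free subgroups is solvable.
\end{cor}

\begin{proof}
In case (2) the image of $H$ in $\Diff(Y)$ is smoothly connected and has no free subgroup. It is not solvable by Lemma~\ref{lem:nolaw}. So the conjecture leaves only case (1), where $\dim G''x<\dim Gx$. The same applies to all terms of the derived series.
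\end{proof}

\subsection{Holomorphic vector fields}
Let $\fg$ be a real Lie algebra of holomorphic vector fields on $X$. We call $x\in X$ \emph{general} for $\fg$ if, for every $k$, the real dimension of the space of $k$-jets $j^k_y\fg$ is constant for $y$ near $x$. By semicontinuity, the general points form a dense $G_\delta$ set.

\begin{lem}\label{lem:general}
Let $x$ be general for $\fg$. Let $T\colon\fg\to\fw(\RR)$ be a homomorphism such that, for every $k$, the $k$-jet of $T(\xi)$ depends only on the $k$-jet of $\xi$ at $x$. Then $T(\fg)$ is not dense.
\end{lem}

\begin{proof}
Assume the contrary and put $\ell(\xi)=T(\xi)(0)\in\RR$. Choose holomorphic coordinates $z$ centered at $x$, and write $\xi_j$ for the holomorphic components of $\xi$.

\emph{Step 1: $\ell$ is a complex linear function of a finite holomorphic jet.}
Let $W$ and $\overline W$ be the algebras of formal holomorphic and antiholomorphic vector fields at $x$. Let $\fa$ be the closure of the image of $\fg\otimes\CC$ in $W\oplus\overline W$. Then $T$ extends to a continuous complex linear homomorphism $\fa\to\fw(\CC)$ with dense image.

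The kernels of the two projections $\fa\to W$ and $\fa\to\overline W$ are commuting ideals. Since $\fw(\CC)$ is simple and nonabelian, $T$ kills one of them. By duality for linearly compact spaces, $\ell$ is then the pullback of a continuous functional on $W$ or on $\overline W$. As $\ell$ is real on $\fg$, complex conjugation gives both expressions. Thus, for some $k$,
\begin{equation}\label{eq:two}
\ell(\xi)=\sum_i a_i\,\xi^{(i)}(x)=\sum_i b_i\,\overline{\xi^{(i)}(x)}\qquad\text{for all }\xi\in\fg,
\end{equation}
where $a_i,b_i\in\CC$ and the $\xi^{(i)}$ enumerate the derivatives $\partial^\alpha\xi_j$ with $|\alpha|\le k$.

\emph{Step 2: extension to nearby points.}
Let $\mathcal A$ be the Noetherian ring of germs at $x$ of complex-valued real analytic functions. Let $\mathcal D$ be the module of maps $D\colon\fg\to\mathcal A$ that can be written in both forms
\[
D\xi=\sum_i a_i\,\xi^{(i)}=\sum_i b_i\,\overline{\xi^{(i)}},\qquad a_i,b_i\in\mathcal A .
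\]
It is finitely generated. The matrix with rows $(\xi^{(i)}(y),\overline{\xi^{(i)}(y)})$, $\xi\in\fg$, has rank $\dim_\RR j^k_y\fg$, which is constant near $x$. So its kernel is a real analytic vector bundle near $x$. Hence \eqref{eq:two} extends to an element $D\in\mathcal D$ with $(D\xi)(x)=\ell(\xi)$.

Put $\mathfrak j=\bigcap_{D\in\mathcal D}\ker D$, so that $\ell(\mathfrak j)=0$. For $\eta\in\fg$, viewed as a real vector field, and $D\in\mathcal D$, the map
\[
\xi\longmapsto\eta(D\xi)-D[\eta,\xi]
\]
again lies in $\mathcal D$. Indeed, in each of the two expressions the derivatives of $\xi$ of order $k+1$ cancel. Therefore $\mathfrak j$ is an ideal of $\fg$. The closure of $T(\mathfrak j)$ is a proper ideal of $\fw(\RR)$, so $T(\mathfrak j)=0$.

\emph{Step 3: every $D\in\mathcal D$ has finite rank.}
Replace $\bar z$ by an independent variable $\zeta$. On a product of two polydiscs that does not depend on $\xi$, the function $f=D\xi$ becomes holomorphic and has the form
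\[
f(z,\zeta)=\sum_i a_i(z,\zeta)\,u_i(z)=\sum_i b_i(z,\zeta)\,v_i(\zeta),
\]
where only the $u_i$ and $v_i$ depend on $\xi$. Let $E_z$ be the linear span of the functions $a_i(z,\cdot)$. Choose $z_0$ with $\dim E_{z_0}$ maximal, and points $\zeta_1,\ldots,\zeta_m$ such that evaluation at them is injective on $E_{z_0}$. It is then injective on $E_z$ for all $z$ near $z_0$.

Since $f(z,\cdot)\in E_z$, the function $f$ is determined by the $m$ functions $f(\cdot,\zeta_r)$. By the second expression, $f(\cdot,\zeta_r)$ lies in the span of the finitely many functions $b_i(\cdot,\zeta_r)$. So $D$ has finite rank.

As $\mathcal D$ is finitely generated, $\mathfrak j$ has finite codimension in $\fg$. By Step~2, $T(\fg)$ is finite-dimensional, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hol}]
The algebras $\fg(G^{(j)})$ consist of holomorphic vector fields. Let $x$ be general for all of them; such points are dense in $X$. Suppose that $\dim G^{(j)}x>0$, and apply Subsection~\ref{ss:smooth} to the group $G^{(j)}$. Case (3) of Proposition~\ref{prop:trans} is excluded by Lemma~\ref{lem:leafspace}, and case (2) by Lemmas~\ref{lem:dense} and~\ref{lem:general}. In the remaining case (1) we have
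\[
\dim G^{(j+2)}x<\dim G^{(j)}x .
\]
So $G^{(2n)}$ fixes $x$, where $n=\dim_\RR X$. By density $G^{(2n)}=1$, and by \eqref{eq:derived} the algebra $\fg(G)$ is solvable too.
\end{proof}

If $G$ is generated by the flows of a family of vector fields, then $\fg(G)$ contains the Lie algebra generated by this family. This gives the second assertion of Theorem~\ref{thm:B}. Finally, a standard example shows that the bound in Theorem~\ref{thm:A} cannot be improved, cf.\ \cite{ET79}.

\begin{exa}\label{exa:sharp}
Let $G_n\subset\Diff(\RR^n)$ consist of the triangular maps
\[
x_i\longmapsto a_i(x_1,\ldots,x_{i-1})\,x_i+b_i(x_1,\ldots,x_{i-1}),\qquad i=1,\ldots,n,
\]
with smooth $a_i>0$ and $b_i$. This group is closed, smoothly connected and solvable. The algebra $\fg(G_n)$ is spanned by the fields $f\,\partial/\partial x_i$ and $fx_i\,\partial/\partial x_i$ with $f=f(x_1,\ldots,x_{i-1})$.

Its derived algebra contains $\partial/\partial x_1$, and bracketing with this field is surjective on the span of the fields with $i\ge2$. So $\fg(G_n)''$ contains a copy of $\fg(G_{n-1})$. Since $\fg(G_1)$ is nonabelian, induction shows that $\fg(G_n)$ has derived length at least $2n$. By \eqref{eq:derived}, so does $G_n$.
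\end{exa}

\end{document}
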